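\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\bm}{\mathbf m}
\newcommand{\dd}{\mathrm d}
\newcommand{\red}{/\!\!/}
\newcommand{\Ga}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Specm}{Specm}
\DeclareMathOperator{\gkdim}{GKdim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
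\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Quantum integrability of finite $W$-algebras]
{QUANTUM INTEGRABILITY\\[0.4em]
AND FIBERS OF CHARACTERS FOR\\[0.4em]
FINITE $W$-ALGEBRAS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two questions about commutative subalgebras of finite
$W$-algebras. First, we prove that the $W$-algebra of any nilpotent
element of any complex reductive Lie algebra has a commutative
subalgebra of the largest possible transcendence degree. Its symbols
form a polynomial completely integrable system on the Slodowy slice.
Second, for all nilpotent elements of the classical Lie algebras, and
for the elements of semisimple type in the exceptional ones, we choose
this subalgebra so that the $W$-algebra is free over it and each of
its characters occurs in at least one and only finitely many
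irreducible modules. For generic characters the last statement is
proved in all types.
\end{abstract}

\maketitle

\section{Introduction}

Finite $W$-algebras originate in the work of Kostant on Whittaker
vectors \cite{Ko3}. Premet \cite{P1} and Gan and Ginzburg \cite{GG}
developed them for arbitrary nilpotent elements as quantizations of
Slodowy slices. We begin with the definition.

Let $\g$ be a reductive Lie algebra of rank $\ell$ over $\C$, and let
$G$ be a connected reductive group with Lie algebra $\g$. We identify
$\g$ with $\g^*$ by a non-degenerate invariant form $(\,,)$. Include a
nilpotent element $e$ in an $\mathfrak{sl}_2$-triple $(e,h,f)$, and let
$\g_j$ be the $j$-eigenspace of $\ad h$. Choose a subspace
$\mathfrak a\subset\g_{-1}$ which is Lagrangian for the form
$(e,[x,y])$, and put
\[
\fm=\mathfrak a\oplus\bigoplus_{j\leqslant-2}\g_j,\qquad
\fm_e=\{x-(e,x)\mid x\in\fm\}.
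\]
The finite $W$-algebra is
\[
W=W(\g,e)=Q^{\ad\fm},\qquad Q=U(\g)/U(\g)\fm_e .
\]
It carries the Kazhdan filtration, and $\gr W$ is the Poisson algebra
of polynomial functions on the Slodowy slice $S=e+\g^f$. Write
\[
\dim S=\ell+2\delta,\qquad b=\ell+\delta=\tfrac12(\dim\g^e+\ell).
\]
A commutative subalgebra of $W$ has transcendence degree at most $b$;
see Lemma~\ref{growth}.

Let $\Ga\subset W$ be a commutative subalgebra and
$\bm\in\Specm\Ga$. The \emph{fiber} of $\bm$ is the set of isomorphism
classes of irreducible $W$-modules which contain a nonzero vector
annihilated by $\bm$. For $\g=\gl_N$, Futorny, Molev and Ovsienko
\cite{FMO} proved that the Gelfand--Tsetlin subalgebra of $W$ is
maximal commutative and that all its fibers are non-empty and finite.
They conjectured that $W$ is free over it. This now follows from the
realization of these algebras as quantized Coulomb branches
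\cite{WWY}, which has also led to a classification of the irreducible
Gelfand--Tsetlin modules; see \cite{We}. The constructions are
specific to type $A$. In the other types one first has to find a
commutative subalgebra of the right size.

\medskip
\emph{Integrability problem: Does $W(\g,e)$ contain a commutative
subalgebra of transcendence degree $b$?}
\medskip

For $e=0$ the answer is given by the shift of argument subalgebras of
Mishchenko and Fomenko \cite{MF}, quantized by Rybnikov \cite{R} and
by Feigin, Frenkel and Toledano Laredo \cite{FFT}. For special
nilpotent elements of classical Lie algebras there are the Bethe
subalgebras of twisted Yangians \cite{NO}; see also \cite{SSX} for the
relation of shifted twisted Yangians to Coulomb branches. Arakawa and
Premet \cite{AP} treated a parallel question for the enveloping
algebras $U(\g^e)$. On the Poisson level, Dinar \cite{D} constructed
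polynomial integrable systems on the slices for a family of
distinguished nilpotent elements. To our knowledge the general case
was open, both for $W$ and for $\C[S]$. Our first theorem settles it.

\medskip
\noindent{\bf Theorem I.} \textit{For every $\g$ and every $e$ there
are $b$ commuting elements of $W(\g,e)$ whose symbols are
algebraically independent. The first $\ell$ of them can be taken to
generate the center. In particular, every Slodowy slice carries a
polynomial completely integrable system which admits a quantization.}
\medskip

The second question is whether such a subalgebra can control
irreducible modules in the way the Gelfand--Tsetlin subalgebra does.
Following Elashvili, Kac and Vinberg \cite{EKV}, we say that $e$ is of
\emph{semisimple type} if $e+F$ is semisimple for some $F$ in the
lowest eigenspace of $\ad h$. The element $0$ is included.

\medskip
\noindent{\bf Theorem II.} \textit{Let $\g$ be classical and $e$
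arbitrary. More generally, suppose that the component of $e$ in every
exceptional simple ideal of $\g$ is of semisimple type. Then the
elements in Theorem~I can be chosen so that the polynomial algebra
$\Ga$ which they generate has the following properties.}
\begin{itemize}
\item[(i)] \textit{$W$ is free as a left and as a right $\Ga$-module.}
\item[(ii)] \textit{For every $\bm\in\Specm\Ga$ the module $W/W\bm$ is
nonzero and has finite length. Hence the fiber of every $\bm$ is
non-empty and finite.}
\end{itemize}
\medskip

Thus the finiteness theorem and the freeness conjecture of \cite{FMO}
have counterparts for all finite $W$-algebras of types $B$, $C$ and
$D$. We do not claim that $\Ga$ is a Harish-Chandra subalgebra, so it
need not act locally finitely on the modules in a fiber.

For generic characters no restriction on the type is needed. As in
\cite{FMO}, a set is called \emph{massive} if it contains a countable
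intersection of dense open sets.

\medskip
\noindent{\bf Theorem III.} \textit{Let $\g$ and $e$ be arbitrary, and
let $\Ga$ be generated by elements as in Theorem~I. There are a
massive subset of $\Specm\Ga$ and a constant $C$ such that for all
$\bm$ in this subset the module $W/W\bm$ is nonzero and has length at
most $C$. The fiber of such $\bm$ is non-empty and has at most $C$
elements.}
\medskip

For simple $\g$, Theorem~II leaves out finitely many nilpotent orbits,
all in exceptional types. Proposition~\ref{stage} applies to some of
them, but we have no proof for all.

\medskip
\noindent{\bf Conjecture.} Theorem~II holds for every $\g$ and every $e$.
\medskip

A shift of argument subalgebra of $U(\g)$ does not in general descend
to $W$. To prove Theorem~I we reduce the completion of $U(\g)$ at $e$
by some of the commuting elements themselves, instead of by $\fm$. The
result is still the completion of $W$, and the remaining commuting
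elements survive in it. Their initial forms lie in $W$, and a growth
estimate shows that there are enough of them. Theorem~II is proved by
reduction in stages along the Jordan blocks of $e$. Both arguments
rest on Theorem~\ref{pencil}, which compares Kirillov--Kostant forms
along a line in $\g$.

\section{Finite $W$-algebras and shift of argument}

\subsection{Standard facts}\label{facts}

Let $M=\exp\fm$ and $r=\dim\fm=\frac12\dim Ge$. The Kazhdan filtration
gives degree $j+2$ to $\g_j$. We use the following results of
\cite{GG,P1} and \cite[Section~2]{P2}.

\begin{itemize}
\item[(W1)] The action map $M\times S\to Y=e+\fm^\perp$ is an
isomorphism, $\gr Q=\C[Y]$ and $\gr W=\C[Y]^M=\C[S]$. So $Q$ is a free
right $W$-module, with a basis lifting the monomials on $M$. The
grading of $\C[S]$ comes from the action $c\cdot X=c^2\Ad(c^{-h})X$,
which contracts $S$ to $e$. The symplectic leaves of $S$ are the
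connected components of its intersections with $G$-orbits, with the
restricted Kirillov--Kostant forms.
\item[(W2)] The center of $U(\g)$ maps isomorphically onto the center
of $W$. The adjoint quotient map is flat on $S$. If $\cN$ is the
nilpotent cone, then $S\cap\cN$ is irreducible of dimension $2\delta$
and has an open leaf.
\item[(W3)] Let $Q'$ be the quotient of $U(\g)$ by the left ideal
generated by the $x-(e,x)$ with $x\in\g_{\leqslant-2}$. The map
$Q'\to Q$ identifies $(Q')^{\ad\g_{<0}}$ with $W$. Hence the
centralizer of the triple $(e,h,f)$ acts on $W$. The derivative of
this action is $\ad\Theta(x)$ for an equivariant Lie algebra
homomorphism $\Theta:\g_0\cap\g^e\to W_{\leqslant2}$, and the symbol
of $\Theta(x)$ is $x|_S$.
\end{itemize}

Let $U_\hbar$ be the $\C[\hbar]$-algebra generated by $\g$ with
relations $xy-yx=\hbar^2[x,y]$. With $\deg\hbar=1$ and
$\deg\g_j=j+2$ it is the Rees algebra of the Kazhdan filtration. The
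algebra itself does not depend on $e$; only its grading does. We write
$W_\hbar=\bigoplus_{n\geqslant0}W_{\hbar,n}$ for the Rees algebra of
$W$. A bar denotes reduction modulo $\hbar$.

\subsection{Shift of argument}

Let $p_1,\dots,p_\ell$ be homogeneous generators of $\C[\g]^G$, of
degrees $n_1,\dots,n_\ell$. For $F\in\g$ write
\[
p_i(X+tF)=\sum_jp^F_{ij}(X)\,t^j .
\]

\begin{thm}[\cite{R,FFT}]\label{MF}
There are $G$-equivariant polynomial maps $F\mapsto a_{ij}(F)$,
homogeneous of degree $j$, from $\g$ to the part of $U(\g)$ of
Poincar\'e--Birkhoff--Witt degree at most $n_i-j$, such that for each
$F$ the elements $a_{ij}(F)$ commute and have images $p^F_{ij}$ in
$S^{n_i-j}(\g)$.
\end{thm}

These are the coefficients of the images of $G$-invariant generators
of the Feigin--Frenkel center under
$x[-n]\mapsto xz^{-n}+\delta_{n1}(F,x)$. We homogenize them with
respect to the Poincar\'e--Birkhoff--Witt degree and regard them as
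commuting elements of $U_\hbar$ with $\overline{a_{ij}(F)}=p^F_{ij}$.
If $F$ is an eigenvector of $\ad h$, they are homogeneous for the
Kazhdan grading.

\subsection{Growth}

\begin{lem}\label{growth}
Let $A\subset W$ be a commutative subalgebra and let $k$ be the
transcendence degree of $\gr A$. Then
$\dim(A\cap W_{\leqslant n})=O(n^k)$, the transcendence degree of $A$
is $k$, and $k\leqslant b$.
\end{lem}

\begin{proof}
Fix a monomial order on $\C[S]$. Polynomials with linearly independent
leading exponents are algebraically independent. So the leading
exponents of $\gr A$ lie in a lattice of rank at most $k$, which gives
the estimate. It follows that $A$ has at most $k$ algebraically
independent elements, and $k$ such elements are obtained by lifting
symbols. Finally, $\gr A$ is Poisson commutative and the bracket on
$S$ has generic rank $2\delta$. Hence $k\leqslant\dim S-\delta=b$.
\end{proof}

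\section{Formal Hamiltonian reduction}

We need to know that the completion of $W$ can be obtained by many
different reductions. The arguments are variants of the quantum
Darboux theorem, which was introduced into the theory of $W$-algebras
by Losev \cite{Lo1}.

\subsection{Formal algebras}

A \emph{formal algebra} is a flat, $\hbar$-adically complete and
separated $\C[[\hbar]]$-algebra $\cA$ such that $\bar\cA$ is a ring of
formal power series in finitely many variables and
$[\cA,\cA]\subset\hbar^2\cA$. Put $\{x,y\}=\hbar^{-2}[x,y]$, and let
$\cM$ be the maximal ideal. Then
$\{\cM^i,\cM^j\}\subset\cM^{i+j-2}$, and finitely generated left
ideals are closed. The bracket at the origin is a skew form on
$\cM/\cM^2$. We denote its rank by $2\rho(\cA)$.

We call $\cA$ \emph{graded} if $\C^\times$ acts on it, rationally on
each $\cA/\cM^k$, and $\hbar$ has weight $1$. In this subsection, when
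the given data are homogeneous, all elements that we construct can be
taken homogeneous, by passing to the appropriate weight components.

A \emph{Weyl system} is a family
$u_1,v_1,\dots,u_k,v_k\in\cM$ with $\{v_i,u_j\}=\delta_{ij}$ and
$\{u_i,u_j\}=\{v_i,v_j\}=0$. Let $\cA'$ be its centralizer. The
commuting derivations $\{v_i,\cdot\}$ and $\{u_i,\cdot\}$ and Taylor's
formula show that every element of $\cA$ is uniquely a series
$\sum u^\alpha v^\beta x_{\alpha\beta}$ with $x_{\alpha\beta}\in\cA'$.
So $\cA'$ is a formal algebra, and $\rho(\cA')=\rho(\cA)-k$.

\begin{defin}
A \emph{constraint of rank $k$} is a left ideal
$I=\cA y_1+\dots+\cA y_k$, where $y_i\in\cM$, $\{y_i,y_j\}\in I$, and
the Hamiltonian vector fields of the $\bar y_i$ are linearly
independent at the origin. The \emph{reduction} of $\cA$ by $I$ is the
algebra
\[
\cA\red I=\{x\in\cA\mid Ix\subset I\}/I .
\]
\end{defin}

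\begin{lem}\label{darboux}
For a constraint $I$ of rank $k$ there is a Weyl system with
$I=\cA v_1+\dots+\cA v_k$. Its centralizer maps isomorphically onto
$\cA\red I$. Consequently $\cA\red I$ is a formal algebra. Modulo
$\hbar$ it consists of the functions on $\{\bar y_1=\dots=\bar y_k=0\}$
which are annihilated by the Hamiltonian vector fields of the
$\bar y_i$.
\end{lem}

\begin{proof}
Put $v=y_1$. The derivation $\{v,\cdot\}$ does not vanish at the
origin, so it maps each $\cM^{j+1}/\cM^{j+2}$ onto $\cM^j/\cM^{j+1}$.
By successive approximation we find $u\in\cM$ with $\{v,u\}=1$. Let
$\cA_1$ be the centralizer of $u,v$. Then $\cA/\cA v=\cA_1[[u]]$, and
$v$ acts on this module as $\hbar^2\partial_u$.

The Leibniz rule gives $\{I,I\}\subset I$. Hence the closed submodule
$J=I/\cA v$ is stable under $\partial_u=\{v,\cdot\}$. If $x\in J$,
then $x(0)=\sum_j(-u)^j\partial_u^jx/j!$ lies in $J$. Therefore
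$J=I_1[[u]]$, where $I_1=I\cap\cA_1$.

For $i\geqslant2$ let $y_i'\in I_1$ be the constant term of the image
of $y_i$ in $J$. Taking constant terms of elements of $J$ gives
$I_1=\sum\cA_1y_i'+\hbar^2I_1$, so the $y_i'$ generate $I_1$. Since
$\{v,y_i\}\in\cM$, we have $y_i'\equiv y_i$ modulo $\C v+\cM^2$. Thus
$I_1$ is a constraint of rank $k-1$ in $\cA_1$, and induction gives
the Weyl system.

Now $\cA/I=\cA'[[u_1,\dots,u_k]]$, with $v_i$ acting as
$\hbar^2\partial_{u_i}$. The elements annihilated by $I$ are those of
$\cA'$. This proves the remaining statements.
\end{proof}

\begin{lem}\label{unique}
Any two Weyl systems of $2\rho(\cA)$ elements have isomorphic
centralizers. If both systems are homogeneous, the isomorphism can be
chosen graded.
\end{lem}

\begin{proof}
Denote the systems by $(z_i)$ and $(z_i')$. Let $\cA'$ be the
centralizer of the $z_i$ and $\cM'$ its maximal ideal. Since
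$\rho(\cA')=0$, we have $\{\cM',\cM'\}\subset\cM'$. After a linear
symplectic change of the $z_i$ we may therefore assume that
$z_i'\equiv z_i+w_i$ modulo $\cM^2$, with $w_i\in\cM'$.

Let $z^i$ be the linear combinations of the $z_j$ with
$\{z^i,z_j\}=\delta_{ij}$, and put $H=\sum z^iw_i$. The derivation
$\{H,\cdot\}$ preserves $\cM$, sends $z_i$ to $w_i$, and sends $\cM'$
into $\cM^2$. So it is nilpotent on each $\cA/\cM^k$. Applying its
exponential to the $z_i$, we may assume that $x_i=z_i'-z_i$ lies in
$\cM^k$ for some $k\geqslant2$.

The commutation relations then give
\[
\{z_i,x_j\}-\{z_j,x_i\}=-\{x_i,x_j\}\in\cM^{2k-2}\subset\cM^k .
\]
On symmetrized monomials in the $z_i$ with coefficients in $\cA'$, the
operators $\{z_i,\cdot\}$ act as partial derivatives. By the
Poincar\'e lemma there is $H\in\cM^{k+1}$ with
$\{H,z_i\}\equiv x_i$ modulo $\cM^{k+1}$. Applying $\exp\{H,\cdot\}$
raises $k$ by one. The product of these automorphisms converges and
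carries one system to the other. In the homogeneous case all the
elements $H$ have weight $2$, so the automorphism is graded.
\end{proof}

\subsection{The completion of $W$}

Let $\widehat U$ be the completion of $U_\hbar$ at the point $e\in\g$.
It is a graded formal algebra with $\rho(\widehat U)=r$. Put
$\widehat W=\prod_{n\geqslant0}W_{\hbar,n}$.

\begin{prop}\label{slice}
Any algebra obtained from $\widehat U$ by successive reductions of
total rank $r$ is isomorphic to $\widehat W$ over $\C[[\hbar]]$. If the
constraints have homogeneous generators, the isomorphism can be chosen
graded.
\end{prop}

\begin{proof}
By Lemma~\ref{darboux} such an algebra is the centralizer of a Weyl
system of $2r$ elements. By Lemma~\ref{unique} it suffices to identify
one of them. The space $\fm_e$ generates a homogeneous constraint $I$
of rank $r$, and there is a natural graded homomorphism
$W_\hbar\to\widehat U\red I$. By (W1) and Lemma~\ref{darboux}, modulo
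$\hbar$ it is the map from $\C[S]$ to its completion at $e$. The
coordinates on $S$ and $\hbar$ have positive weights. So the
homomorphism is bijective in each weight, and it extends to an
isomorphism $\widehat W\to\widehat U\red I$.
\end{proof}

\section{Kirillov--Kostant forms along a line}

\subsection{Cyclic pairs}

Let $(e_1,h_1,f_1)$ be an $\mathfrak{sl}_2$-triple, possibly zero, and
let $S_1$ be its Slodowy slice. Denote by $\g(j)$ the eigenspaces of
$\ad h_1$, and by $d$ its largest eigenvalue. We call $(e_1,F)$ a
\emph{cyclic pair} if $F\in\g(-d)$ and $s=e_1+F$ is semisimple. When
$e_1=0$ this only says that $F$ is semisimple. Put
\[
\fl=\g(0)\cap\g^s=\g(0)\cap\g^{e_1}\cap\g^F .
\]
The automorphism $\theta=\exp\big(2\pi i\ad h_1/(d+2)\big)$ multiplies
$s$ by a scalar and has fixed algebra $\g(0)$. Hence
$\fl=(\g^s)^\theta$ is reductive, and the form is non-degenerate on
it. Let $L\subset G$ be the corresponding connected subgroup, and let
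$X\mapsto X'$ be the orthogonal projection $\g\to\fl$.

\begin{thm}\label{pencil}
Let $Z\subset S_1$ be a smooth irreducible locally closed subvariety
on which all the $p^F_{ij}$ are constant. Suppose that $Z$ lies in one
$G$-orbit $\cO$ and that its projection to $\fl$ lies in one $L$-orbit
$\cO'$. Then the Kirillov--Kostant forms of $\cO$ and $\cO'$ have the
same pullback to $Z$.
\end{thm}

We will pull back the form by $X\mapsto X+tF$ and show that the result
has no poles in $t$. The argument is in the spirit of the proofs that
the global nilpotent cone is isotropic; see \cite{Gi1}.

\subsection{Isospectral elements}

Let $K$ be an algebraic closure of $\C(Z)$, and let $\partial_k$ be
the partial derivatives with respect to a transcendence basis. We
consider fields $E\supset K$ to which the $\partial_k$ are extended as
commuting derivations. An element is \emph{constant} if all
$\partial_k$ annihilate it. Elements algebraic over the constants are
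constant.

Call $X\in\g(E)$ \emph{isospectral} if all $p_i(X)$ are constant. A
fiber of the adjoint quotient consists of finitely many orbits, so
over $\bar E$ such an $X$ is conjugate to a constant element. Hence
the linear equations $\partial_kX=[\eta_k,X]$ have solutions
$\eta_k\in\g(E)$. Put
\[
\Om(X)_{kl}=(X,[\eta_k,\eta_l])\in E .
\]
This does not depend on the choice of the $\eta_k$, and
$\Om(cX)=c\,\Om(X)$ for constant $c$. For the generic point of $Z$ it
is the pullback of the Kirillov--Kostant form. For $g\in G(\bar E)$ we
have
\begin{equation}\label{gauge}
\Om(\Ad(g)X)=\Om(X)-\dd(X,g^{-1}\dd g),
\end{equation}
where $(\dd\alpha)_{kl}=\partial_k\alpha_l-\partial_l\alpha_k$. For
constant $X$ this is the Maurer--Cartan equation. The general case
follows by writing $X$ as a conjugate of a constant element.

Fix a Borel subgroup $B\subset G$, with Lie algebra $\fb$, and put
$\fn=[\fb,\fb]$. The next lemma is the classical isotropy of orbital
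varieties; cf.\ \cite[Section~3.3]{CG}.

\begin{lem}\label{borel}
If $X\in\fb(E)$ is isospectral, then $\Om(X)=0$.
\end{lem}

\begin{proof}
An isospectral $y\in\fb(\bar E)$ has constant image in $\fb/\fn$. For
$\beta\in B(\bar E)$ the form $(y,\beta^{-1}\dd\beta)$ depends only on
this image and on the image of $\beta$ in the maximal torus, so it is
closed. By \eqref{gauge}, $\Om(\Ad(\beta)y)=\Om(y)$.

Write $X=\Ad(\beta w\beta')X_0$, where $X_0\in\fb$ is constant,
$\beta,\beta'\in B(\bar E)$, and $w$ is a constant representative of a
Weyl group element. Both $\Ad(\beta')X_0$ and
$\Ad(w\beta')X_0=\Ad(\beta^{-1})X$ lie in $\fb$. Therefore
\[
\Om(X)=\Om(\Ad(w\beta')X_0)=\Om(\Ad(\beta')X_0)=\Om(X_0)=0 .
\qedhere
\]
\end{proof}

\begin{lem}\label{regular}
Let $R=K[[\tau]]$, and suppose that the $\partial_k$ are extended to
continuous commuting derivations of $R$. Let $X\in\g(R)$ be
isospectral.
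\begin{itemize}
\item[(i)] If the eigenvalues of $\ad X$ lie in $R$, then $\Om(X)$ has
entries in $R$.
\item[(ii)] If $\tau$ is constant, then $\Om(X)$ has entries in $R$,
and its value at $\tau=0$ is $\Om(X|_{\tau=0})$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Over $K((\tau))$ the semisimple part of $X$ lies in a split Cartan
subalgebra, so its centralizer is split. By the Jacobson--Morozov
theorem the nilpotent part lies in a Borel subalgebra of this
centralizer defined over $K((\tau))$. Thus $X$ lies in a Borel
subalgebra of $\g$ defined over $K((\tau))$. Since $G/B$ is proper and
$G\to G/B$ is locally trivial, $X=\Ad(g)x$ with $g\in G(R)$ and
$x\in\fb(R)$. By \eqref{gauge} and Lemma~\ref{borel},
\[
\Om(X)=-\dd(x,g^{-1}\dd g),
\]
and the right hand side has entries in $R$.

(ii) The characteristic polynomial of $\ad X$ has coefficients in
$\C[[\tau]]$. After replacing $\tau$ by a root of it we are in case
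(i). Since $\tau$ is constant, we may put $\tau=0$ in the last formula,
and we obtain the same formula for $X|_{\tau=0}$.
\end{proof}

\subsection{Proof of Theorem~\ref{pencil}}

Let $X\in\g(K)$ be the generic point of $Z$, and let $t$ be a constant
variable. By assumption $X+tF$ is isospectral. So
$\Om_t=\Om(X+tF)$ has entries in $K(t)$.

We first show that $\Om_t$ has no pole at any $t_0\in K$. Put
$\tau=t-t_0$. If $t_0\in\C$, apply Lemma~\ref{regular}(ii), which also
gives $\Om_0=\Om(X)$. Let $t_0\notin\C$. The eigenvalues of
$\ad(X+tF)$ are algebraic over $\C(t)$, so their poles and branch
points lie in $\C\cup\{\infty\}$. Hence they belong to $K[[\tau]]$.
The derivations preserve this ring, as
$\partial_k\tau=-\partial_kt_0$. So Lemma~\ref{regular}(i) applies.

Now let $t=\ep^{-d-2}$. Write $X=e_1+\sum_{j\geqslant0}X_j$ with
$X_j\in\g(-j)$. Then
\[
\Ad(\ep^{-h_1})(X+tF)=\ep^{-2}y,\qquad
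y=s+\sum_{j\geqslant0}\ep^{j+2}X_j ,
\]
so $\Om_t=\ep^{-2}\Om(y)$. We have an orthogonal decomposition
$\g=\g^s\oplus[\g,s]$, and $\ad s$ is invertible on the second summand.
Successive approximation gives
\[
y=\Ad(g)(s+\ep^2\xi),\qquad g=\exp(\ep^2\zeta),
\]
where $\xi$ and $\zeta$ are power series in $\ep$ with values in
$\g^s$ and $[\g,s]$. The constant term of $\xi$ is the projection of
$X_0$ to $\g^s$. This projection commutes with $\theta$, so the
constant term lies in $\fl$ and equals $X'$.

We have $g^{-1}\dd g=\ep^2\dd\zeta+O(\ep^4)$, and $\dd\zeta$ is
orthogonal to $\g^s$. Hence \eqref{gauge} gives
\[
\Om(y)=\Om(s+\ep^2\xi)+O(\ep^4).
\]
The invariants of $s+\ep^2\xi$ in the reductive algebra $\g^s$ are
algebraic over its invariants in $\g$, so they are constant. Thus
$\Om(s+\ep^2\xi)$ can be computed inside $\g^s$, where $s$ is central
and constant. By Lemma~\ref{regular}(ii) for $\g^s$,
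\[
\Om(s+\ep^2\xi)=\ep^2\Om(\xi)=\ep^2\Om(X')+O(\ep^3).
\]
So $\Om_t$ is a polynomial in $t$ with the finite value $\Om(X')$ at
infinity. It is therefore independent of $t$, and $\Om(X)=\Om(X')$.
Since $X'$ stays in one $L$-orbit, $\Om(X')$ can be computed with
$\eta_k\in\fl(K)$. It is thus the pullback of the form on $\cO'$.
\qed

\medskip

We record a known consequence; see \cite{PY} for part (i) and
\cite{Mo} for part (ii).

\begin{cor}\label{shift}
Let $\mu\in\g$ be regular semisimple. Let $\pi:\g\to\C^N$ be the map
with components $p^\mu_{ij}$, $0\leqslant j<n_i$, where
$N=\frac12(\dim\g+\ell)=b+r$.
\begin{itemize}
\item[(i)] At a general point of any nilpotent orbit $\cO$ the rank of
$\pi|_\cO$ is at least $\frac12\dim\cO$.
\item[(ii)] All non-empty fibers of $\pi$ have codimension $N$.
\end{itemize}
\end{cor}

\begin{proof}
Take the cyclic pair $(0,\mu)$. Then $S_1=\g$, and $\fl$ is a Cartan
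subalgebra. The linear components of $\pi$ are the differentials of
the $p_i$ at $\mu$, which span $\fl$ by \cite{Ko2}. So $X'$ is constant
on the fibers of $\pi$. By Theorem~\ref{pencil} the fibers of
$\pi|_\cO$ are isotropic, which gives (i). The zero fiber lies in
$\cN$, so its dimension is at most $\frac12\dim\cN=\dim\g-N$. Since
the components of $\pi$ are homogeneous, (ii) follows by
semicontinuity.
\end{proof}

\section{Quantum integrability}

\subsection{Commuting elements in the completion}

Let $\mathcal S=\widehat W/\hbar\widehat W$ be the completion of
$\C[S]$ at $e$.

\begin{prop}\label{formal}
The maximal ideal of $\widehat W$ contains commuting elements
$c_1,\dots,c_b$ such that $\bar c_1,\dots,\bar c_b$ is a regular
sequence in $\mathcal S$.
\end{prop}

\begin{proof}
By Corollary~\ref{shift}(i), after conjugating $\mu$ we may assume
that $\pi|_{Ge}$ has rank at least $r$ at $e$. Consider the $N$
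commuting elements
\[
a_{ij}(\mu)-p^\mu_{ij}(e)\in\widehat U,\qquad 0\leqslant j<n_i .
\]
Label them $y_1,\dots,y_r,c_1,\dots,c_b$, so that the differentials of
the $\bar y_i$ are independent on $T_e(Ge)$. Then the $y_i$ generate a
constraint $I$ of rank $r$. The $c_i$ commute with the $y_j$, so they
define commuting elements of $\cA'=\widehat U\red I$. By
Proposition~\ref{slice}, $\cA'\simeq\widehat W$.

By Corollary~\ref{shift}(ii) the $\bar y_j$ and $\bar c_i$ together
form a regular sequence in $\widehat U/\hbar\widehat U$. By
Lemma~\ref{darboux} the quotient of this ring by the $\bar y_j$ is
$\bar\cA'[[u_1,\dots,u_r]]$, and the images of the $\bar c_i$ lie in
$\bar\cA'$. So they form a regular sequence in $\bar\cA'$.
\end{proof}

The constraint used here is not homogeneous, and the $c_i$ need not
lie in $W_\hbar$. For a nonzero element $x$ of $\widehat W$ or of
$\mathcal S$, let $\nu(x)$ be the lowest weight occurring in $x$. The
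component of that weight is the \emph{initial form} of $x$.

\begin{lem}\label{order}
There is a constant $C$ such that, for every nonzero polynomial $P$ of
degree at most $n$ in $b+1$ variables, the element
$P(\hbar,c_1,\dots,c_b)$ is nonzero and
$\nu\big(P(\hbar,c_1,\dots,c_b)\big)\leqslant C(n+1)$.
\end{lem}

\begin{proof}
Extend $\bar c_1,\dots,\bar c_b$ to a system of parameters of
$\mathcal S$. It generates a power series subring $T$ over which
$\mathcal S$ is free of finite rank. Let $\mathfrak t$ be the maximal
ideal of $T$. There is $C_0$ such that $\nu(x)\geqslant C_0k$ implies
$x\in\mathfrak t^k\mathcal S$, because $\mathfrak t\mathcal S$ contains
a power of the maximal ideal of $\mathcal S$. By freeness,
$\mathfrak t^k\mathcal S\cap T=\mathfrak t^k$. A nonzero polynomial
$P_0$ of degree at most $n$ in the $\bar c_i$ does not lie in
$\mathfrak t^{n+1}$. Hence $\nu(P_0(\bar c))<C_0(n+1)$.

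Write $P=\hbar^k(P_0+\hbar P_1)$, where $k\leqslant n$ and $P_0\ne0$
does not involve $\hbar$. Since $\nu(x)\leqslant\nu(\bar x)$ whenever
$\bar x\ne0$, we obtain $\nu(P(\hbar,c))\leqslant n+C_0(n+1)$.
\end{proof}

\subsection{Proof of Theorem I}

Let $A_\hbar\subset W_\hbar$ be the span of the initial forms of all
elements of $\C[\hbar,c_1,\dots,c_b]$. Since $W_\hbar$ is a domain,
the initial form of a product is the product of the initial forms. So
$A_\hbar$ is a commutative graded subalgebra containing $\hbar$.

Passing to initial forms preserves the dimension of a
finite-dimensional subspace. Taking $C$ to be an integer in
Lemma~\ref{order}, we get
\[
\sum_{k\leqslant C(n+1)}\dim A_{\hbar,k}\geqslant\binom{n+b+1}{b+1}.
\]
Multiplication by $\hbar$ shows that $\dim A_{\hbar,k}$ does not
decrease with $k$. Hence $\dim A_{\hbar,k}\geqslant\gamma k^b$ for
some $\gamma>0$ and all large $k$.

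Let $A\subset W$ be generated by the center of $W$ and by the image of
$A_\hbar$ under $\hbar\mapsto1$. It is commutative, and $A_{\hbar,k}$
embeds in $A\cap W_{\leqslant k}$. By Lemma~\ref{growth}, $\gr A$ has
transcendence degree $b$. By (W2) the symbols $p_i|_S$ of the
generators of the center are algebraically independent. Extend them to
a homogeneous transcendence basis of $\gr A$, and lift the new
elements to $A$. \qed

\section{Reduction by stages}
\subsection{Isotropic families}

We call a closed subset of a Poisson variety \emph{isotropic} if it is
a finite union of smooth locally closed subvarieties, each contained
in a symplectic leaf and isotropic in it.

\begin{defin}
An \emph{isotropic family} for $(\g,e)$ is a finite set of commuting
homogeneous elements of positive degree in $W_\hbar$ whose reductions
modulo $\hbar$ have an isotropic set of common zeros in $S$.
\end{defin}

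For the general idea of reduction by stages for $W$-algebras see
\cite{GJ}. Proposition~\ref{slice} allows us to use it under a single
condition on dimensions.

\begin{prop}\label{stage}
Let $(e_1,F)$ be a cyclic pair, $e_2\in\fl$ a nilpotent element, and
$e=e_1+e_2$. Suppose that
\begin{equation}\label{dim}
\dim Ge=\dim Ge_1+\dim Le_2 .
\end{equation}
If $(\fl,e_2)$ has an isotropic family, then so does $(\g,e)$.
\end{prop}

\begin{proof}
Include $e_2$ in a triple $(e_2,h_2,f_2)$ in $\fl$. It commutes with
the triple of $e_1$, and we take the sum of the two as the triple of
$e$. Let $\fm_1\subset\g$ and $\fm_2\subset\fl$ be the subalgebras
attached to $e_1$ and $e_2$, with $\fm_1$ chosen stable under
$\ad h_2$. Let $S_2\subset\fl$ be the slice at $e_2$. All gradings
below refer to $h=h_1+h_2$.

The elements $x-(e_1,x)$, $x\in\fm_1$, vanish at the point $e\in S_1$.
They generate a homogeneous constraint of rank $\frac12\dim Ge_1$ in
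$\widehat U$. Let $\cA_1$ be the reduction. It receives a graded
homomorphism from $W_\hbar(\g,e_1)$. By (W1) and Lemma~\ref{darboux},
$\bar\cA_1$ is the completion of $\C[S_1]$ at $e$.

By (W3) we have a graded homomorphism $\Theta:U_\hbar(\fl)\to\cA_1$,
which modulo $\hbar$ is the pullback along $X\mapsto X'$. The element
$F$ is centralized by $\g(j)$ for $j<0$ and by $L$, and it is an
eigenvector of $\ad h$. Hence, again by (W3), the $a_{ij}(F)$ define
commuting homogeneous elements of $\cA_1$ which commute with
$\Theta(\fl)$.

The elements $\Theta(x)-(e_2,x)$, $x\in\fm_2$, generate a homogeneous
constraint of rank $\frac12\dim Le_2$ in $\cA_1$. Let $\cA_2$ be the
reduction. It receives $W_\hbar(\fl,e_2)$ and the $a_{ij}(F)$, and
their images commute. By (W1) for $\fl$,
\[
\{X\in S_1\mid X'\in e_2+\fm_2^\perp\}\simeq M_2\times\Sigma,
\qquad
\Sigma=\{X\in S_1\mid X'\in S_2\}.
\]
So $\bar\cA_2$ is the completion of $\C[\Sigma]$ at $e$. Here $\Sigma$
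is an affine subspace, stable under the action of $\C^\times$. It is a
Hamiltonian reduction of $S_1$ by a free action, so its leaves are the
components of its intersections with $G$-orbits, with the restricted
forms.

By \eqref{dim} the total rank of the two constraints is $r$.
Proposition~\ref{slice} gives a graded isomorphism
$\cA_2\simeq\widehat W$. It takes homogeneous elements to elements of
$W_\hbar$. Modulo $\hbar$ it shows that the coordinates on $\Sigma$
have positive weights, and it restricts to a Poisson isomorphism
$\C[\Sigma]\simeq\C[S]$.

Take an isotropic family for $(\fl,e_2)$, with zero set
$N_2\subset S_2$. Add to its image in $\cA_2$ the images of those
$a_{ij}(F)$ which have positive weight. The other $p^F_{ij}$ are
constant on $\Sigma$. So the zero set of this commuting family is
\[
N=\{X\in\Sigma\mid X'\in N_2
\text{ and }p^F_{ij}(X)=p^F_{ij}(e)\text{ for all }i,j\}.
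\]
The equations with $j=0$ show that $N\subset\cN$. Therefore $N$ is a
finite union of smooth irreducible locally closed subvarieties $Z$,
each lying in one $G$-orbit and projecting into one of the isotropic
pieces of $N_2$. By Theorem~\ref{pencil} the symplectic form vanishes
on each $Z$. Hence $N$ is isotropic.
\end{proof}

\subsection{$W$-algebras of classical type}

\begin{thm}\label{classical}
Under the hypothesis of Theorem~II, the pair $(\g,e)$ has an isotropic
family.
\end{thm}

\begin{proof}
We use induction on $\dim\g$. If $\g$ is abelian, a basis of $\g$ is
such a family. If $\g$ is not abelian and $e=0$, apply
Proposition~\ref{stage} to the pair $(0,\mu)$ with $\mu$ regular
semisimple.

Let $e\ne0$, and choose a simple ideal in which $e$ has a nonzero
component. We will find a cyclic pair $(e_1,F)$ in this ideal, with
$e_1\ne0$, such that $e_2=e-e_1$ lies in $\fl$, condition \eqref{dim}
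holds, and $(\fl,e_2)$ again satisfies the hypothesis. Since
$\fl\subset\g(0)\ne\g$, Proposition~\ref{stage} then finishes the
proof. The other ideals lie in $\fl$ and contribute equally to both
sides of \eqref{dim}. So we may assume that $\g$ is simple.

If $\g$ is exceptional, take $e_1=e$, $e_2=0$, and $F$ as in the
definition of semisimple type.

Let $\g=\g(V)$ be $\mathfrak{sl}(V)$, $\mathfrak{so}(V)$ or
$\mathfrak{sp}(V)$, and let $m\geqslant2$ be the size of the largest
Jordan block of $e$. Decompose $V=V_1\oplus V_2$ as a module over the
triple, orthogonally if $V$ carries a form, as follows. In each case
$e_i$ is the restriction of $e$ to $V_i$, extended by zero.

\smallskip
(a) Let $\g=\mathfrak{sl}(V)$, or $\g=\mathfrak{sp}(V)$ with $m$ even,
or $\g=\mathfrak{so}(V)$ with $m$ odd. Take for $V_1$ a single block
of size $m$. Then $e_1$ is principal in $\g(V_1)$. The largest
eigenvalue of $\ad h_1$ on $\g(V_1)$ is $2m-2$ in the first two cases,
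and $2m-4$, with $m\geqslant3$, in the third. On $V_1\otimes V_2$ the
eigenvalues are at most $m-1$, so the former value is $d$. Let $F$ be
a lowest root vector of $\g(V_1)$. Then $e_1+F$ is a cyclic element of
Kostant, which is semisimple \cite{Ko1}.

\smallskip
(b) In the remaining cases the blocks of size $m$ come in pairs. Take
$V_1=E\oplus E^*$, where $E$ and $E^*$ are isotropic blocks of size
$m$. Then $e_1$ is principal in $\gl(E)\subset\g(V_1)$. Let $F$ be a
lowest root vector of $\gl(E)$. Its weight $2-2m$ is the lowest weight
of $h_1$ on $\operatorname{End}V$. Again $e_1+F$ is semisimple.

\smallskip
In both cases $V_1\otimes V_2$ has no invariants of the triple of
$e_1$, and $\g(V_2)$ commutes with $e_1$, $h_1$ and $F$. So $\fl$ is
the sum of $\g(V_2)$ and a reductive algebra of dimension at most $3$
commuting with it. In particular $e_2\in\fl$, and $\fl$ has no
exceptional ideals.

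It remains to check \eqref{dim}. The tensor product of Jordan blocks
of sizes $m$ and $k\leqslant m$ has $k$ blocks. Hence $e$ and $e_1$
have kernels of the same dimension on $V_1\otimes V_2$, and likewise
on the two off-diagonal summands in type $A$. On the part of $\g$
which acts in $V_1$ they act identically. Therefore
\[
\dim\g^{e_1}-\dim\g^e=\dim\g(V_2)-\dim\g(V_2)^{e_2}=\dim Le_2 ,
\]
which is \eqref{dim}.
\end{proof}

\begin{remark}
In type $A$ the element $F$ has rank one, and for $X\in S_1$ the
coefficient of $t$ in $\det(z-X-tF)$ is a constant multiple of the
characteristic polynomial of the $V_2$-block of $X$. So the
construction removes the longest Jordan block at each step, as does
the chain of subalgebras used in \cite{FMO}. Case (b) has no analogue
in that chain.
\end{remark}

\section{Fibers of characters}

An irreducible module belongs to the fiber of $\bm$ if and only if it
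is a quotient of $W/W\bm$. For a character $\lambda$ of the center of
$W$ we denote the corresponding quotient of $W$ by $W_\lambda$.

\subsection{Proof of Theorem II}

By Theorem~\ref{classical} there is an isotropic family. Let
$N\subset S$ be its zero set. The leaves of $S$ have dimension at most
$2\delta$, so $\dim N\leqslant\delta$.

The restrictions of the family to $S\cap\cN$ generate a graded Poisson
commutative algebra. By (W2) its dimension $k$ is at most $\delta$. By
Noether normalization it is finite over a subalgebra generated by $k$
homogeneous elements of positive degree. Lift them to homogeneous
polynomials $\gamma_1,\dots,\gamma_k$ in the members of the family.
Then the $\ell+k$ functions
\begin{equation}\label{sequence}
p_1|_S,\ \dots,\ p_\ell|_S,\ \bar\gamma_1,\ \dots,\ \bar\gamma_k
\end{equation}
have the zero set $N\cap\cN$. This set contains $e$ and has
codimension at least $\ell+\delta$ in $S$. Hence $k=\delta$, and
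\eqref{sequence} is a regular sequence of $b$ homogeneous elements.

Let $\Ga\subset W$ be generated by the center and by the images of the
$\gamma_i$ at $\hbar=1$. Its $b$ generators commute, and their symbols
are the functions \eqref{sequence}. So they are as in Theorem~I, and
$\C[S]$ is a free graded module over $\gr\Ga$. Lifting a homogeneous
basis gives a basis of $W$ as a left and as a right $\Ga$-module. This
proves (i) and shows that $W/W\bm\ne0$ for every $\bm$.

Since $\Ga$ contains the center, $W/W\bm$ is a module over some
$W_\lambda$. The functions \eqref{sequence} are symbols of elements of
$\bm$, so the associated variety of this module lies in the isotropic
set $N\cap\cN$. The algebra $W_\lambda$ is the algebra of global
sections of a filtered quantization of the Springer resolution of
$S\cap\cN$, which is a conical symplectic resolution \cite{Gi2,Lo2}.
For such algebras Losev \cite{Lo3} proved that every holonomic module
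has finite length. Here holonomic means finitely generated, with
associated variety meeting each symplectic leaf in an isotropic
subvariety. Thus $W/W\bm$ has finite length, which proves (ii). \qed

\subsection{Proof of Theorem III}

Filter $W$ by the right $\Ga$-modules $W_{\leqslant n}\Ga$. The
associated graded space is a cyclic module over $\C[S]\otimes\Ga$. By
generic freeness there is a nonzero $\varphi\in\Ga$ such that all its
graded components become projective over $\Ga[\varphi^{-1}]$. If
$\varphi\notin\bm$, the image of $W_{\leqslant n}$ in $W/W\bm$
therefore has dimension
\[
H(n)=\operatorname{rank}_\Ga\,(W_{\leqslant n}\Ga).
\]
In particular $W/W\bm\ne0$, as $H(0)=1$. Choosing $H(n)$ elements of
$W_{\leqslant n}$ which are independent over $\Ga$, we get
\[
H(n)\,\dim(\Ga\cap W_{\leqslant n})\leqslant\dim W_{\leqslant2n}.
\]
Since $\dim S-b=\delta$, it follows that $H(n)=O(n^\delta)$.

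Let $\lambda$ be the central character determined by $\bm$. Outside
countably many hypersurfaces, $\lambda$ has no integral roots. Then
all Verma modules with this central character are irreducible, and by
Duflo's theorem the quotient $U_\lambda$ of $U(\g)$ is simple. These
conditions and $\varphi\notin\bm$ define a massive set.

For such $\lambda$ let $V$ be a nonzero finitely generated
$W_\lambda$-module. By (W1), $Q\otimes_WV$ is a nonzero finitely
generated $U_\lambda$-module of Gelfand--Kirillov dimension at most
$\gkdim V+r$. It is faithful, so Gabber's inequality
\cite[Theorem~9.11]{KL} gives
\[
2(\gkdim V+r)\geqslant\gkdim U_\lambda=\dim\cN=2(\delta+r).
\]
Thus every nonzero subquotient of $W/W\bm$ has Gelfand--Kirillov
dimension exactly $\delta$.

For a module $V$ of dimension $\delta$ with a good filtration, the
multiplicity $\lim n^{-\delta}\dim V_{\leqslant n}$ is bounded below by
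a positive constant depending only on the weights of the coordinates
on $S$. It is additive in exact sequences. The multiplicity of
$W/W\bm$ is $\lim n^{-\delta}H(n)$, which does not depend on $\bm$.
Hence the length of $W/W\bm$ is bounded on our massive set. \qed

\end{document}
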